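\documentclass{amsart}

\usepackage{amssymb, amsmath, a4wide}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\F{\mathbb{F}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\sA{\mathcal{A}}
\newcommand\sG{\mathcal{G}}
\newcommand\sL{\mathcal{L}}
\newcommand\sN{\mathcal{N}}
\newcommand\sO{\mathcal{O}}
\newcommand\sP{\mathcal{P}}
\newcommand\kbar{{\overline{k}}}
\newcommand\Kbar{{\overline{K}}}
\newcommand\sEnd{\mathcal{E}nd}
\newcommand\sHom{\mathcal{H}om}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\per{per}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\inv{inv}
\DeclareMathOperator\Cor{Cor}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\pr{pr}
\newcommand\HH{{\rm H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
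\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{The period-index problem for Brauer groups of curves of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
Let $C$ be a curve of genus~$2$ over a number field. We prove that every class
of odd period~$n$ in the Brauer group of~$C$ has index dividing~$n^2$. This is
the bound predicted by the period-index conjecture, and it is sharp. We impose no
local condition on the class, and we assume no conjecture on zero-cycles or on
Tate-Shafarevich groups. More generally, on a curve of genus $g \geq 2$ over a
number field, every Brauer class of period~$n$ prime to~$g!$ has index
dividing~$n^g$.
\end{abstract}

\maketitle

\section{Introduction}

The period of a class $\alpha$ in the Brauer group of a field is its order, and
the index of $\alpha$ is the degree of the division algebra that represents it.
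The period divides the index, and the two have the same prime factors. The
period-index problem asks which power of the period is divisible by the index.
Over the function field of a complex surface the two invariants agree, by a
theorem of de~Jong~\cite{dejong}. One dimension higher, we have
\begin{equation}\label{conjecture}
\ind(\alpha) \mid \per(\alpha)^2
\end{equation}
over function fields of $p$-adic curves (see~\cite{saltman,parsur}) and of
surfaces over finite fields (see~\cite{lieblichtwo}).

The period-index conjecture for arithmetic surfaces predicts
that~\eqref{conjecture} also holds over the function field of a curve~$C$ over a
number field~$k$, provided that the period is odd or $k$ is totally imaginary.
For background, see~\cite{abgv,lps}. Lieblich, Parimala and Suresh~\cite{lps}
deduce a uniform period-index bound for these fields from the conjecture of
Colliot-Th\'el\`ene on zero-cycles. Unconditionally, Iyer and
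Parimala~\cite{iyerpar} show that period and index agree for everywhere locally
trivial classes of period~$2$ on a curve of genus~$2$ with a rational point.
Their result is tied to intersections of two quadrics (see also~\cite{retour}),
and thereby to the prime~$2$.

We are concerned with the unramified classes, that is, with the elements of
$\Br(C)$. Suppose that $C$ has a rational point, genus~$g$, and Jacobian~$J$.
Then a class $\alpha \in \Br(C)$ of period~$n$ is the sum of a class given by a
torsor~$Y$ under~$J$ and a constant class. Splitting the torsor bounds the index
by a power of~$n$ whose exponent is linear in~$g$, cf.~\cite{clark,huymat}. For
odd~$n$, theta groups show that $\alpha$ differs by a constant class of period
dividing~$n$ from a class of index dividing~$n^g$
(Proposition~\ref{raynaudbundle}). Splitting this constant gives
$\ind(\alpha) \mid n^{g+1}$. That is enough for~\eqref{conjecture} in genus~$1$,
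but in genus~$2$ it only gives~$n^3$.

In this paper we show that the constant costs nothing as soon as $g \geq 2$. For
every curve~$C$ of genus $g \geq 2$ over a number field and every
$\alpha \in \Br(C)$ of period prime to~$g!$, we prove
$$
\ind(\alpha) \mid \per(\alpha)^g,
$$
cf.\ Theorem~\ref{maintheorem}. In genus~$2$ this settles the conjecture for all
unramified classes of odd period, and the exponent cannot be lowered
(Corollary~\ref{genustwo} and Remark~\ref{sharp}). We do not treat ramified
classes or classes of even period.

As in the work of Lieblich~\cite{lieblichtwisted} and in~\cite{lps}, the question
is translated into one about a twisted moduli space~$U$ of stable bundles
on~$C$. A point~$x$ of~$U$ gives an Azumaya algebra on~$C$ with torsor~$Y$, whose
constant part is the value at~$x$ of a class $c \in \Br(U)$. We can construct a
rational point~$x_0$, but $c(x_0)$ is in general not the constant that we need.
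The main new step is to construct a closed point~$x'$, of some degree~$d$ that we
do not control, with the following behaviour at each bad place. One conjugate
of~$x'$ has the right constant, and the other $d-1$ conjugates are close
to~$x_0$. On a suitable complete curve in~$U$, the divisor $x'-(d-1)x_0$ of
degree~$1$ is then locally equivalent, modulo a power of~$n$, to a divisor all of
whose points have the right constant. Such a divisor can be moved globally.

In Section~\ref{sectionsetup} we define twisted bundles and their moduli space,
and we give two constructions of them. In Section~\ref{sectionlocal} we find,
over a local field, zero-cycles on~$Y$ with sum zero and with controlled degree.
In Section~\ref{sectionapprox} we prove an approximation theorem for twisted
bundles, and we use the local zero-cycles to produce the residue field of~$x'$.
Section~\ref{sectionsplit} contains the moving lemma for divisors. In
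Section~\ref{sectionindex} we combine these results to bound the index.

\section{Set-up}\label{sectionsetup}

All fields have characteristic zero, and a local field is a finite extension of
some~$\Q_\ell$. We write $G_K$ for the absolute Galois group of a field~$K$.
Curves are smooth, projective and geometrically connected. The period and index
of a Brauer class on a curve are those of its restriction to the function field.
The index of a class is the product of the indices of its primary components. A
finite extension of degree prime to~$p$ changes neither the period nor the index
of a $p$-primary class.

We freely use the following facts, for which we refer to~\cite{ctsk}. Over a
local field, a Brauer class killed by~$n$ is split by every extension of degree
divisible by~$n$, corestriction is injective on Brauer groups, and the evaluation
of a Brauer class on the rational points of a variety is locally constant. For a
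number field~$K$, the sequence
\begin{equation}\label{abhn}
0 \to \Br(K) \to \bigoplus_v \Br(K_v) \xrightarrow{\ \sum \inv_v\ } \Q/\Z \to 0
\end{equation}
is exact.

\begin{definition}
Let $X$ be a curve over a number field~$K$ and take $b \in \Br(X)$. A place~$v$
of~$K$ is good for~$b$ if $b$ vanishes at every closed point of~$X_{K_v}$.
\end{definition}

All but finitely many places are good, because $b$ extends to a proper model
of~$X$ over a ring of $S$-integers and the ring of integers of a local field has
trivial Brauer group. If $b$ has odd order, then the archimedean places are good.

Let $k$ be a field, let $C$ be a curve of genus $g \geq 2$ over~$k$, and fix a
point $o \in C(k)$. Let $J$ be the Jacobian of~$C$ and $\Theta \subset J$ the
theta divisor determined by~$o$. Fix an odd integer $n>1$ and a cocycle
$\xi \colon G_k \to J[n](\kbar)$. We use the same letter for the restriction
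of~$\xi$ to any extension~$K$ of~$k$.

Tsen's theorem and the Hochschild-Serre spectral sequence give an isomorphism
\begin{equation}\label{brauersplit}
\Br(C_K) \cong \HH^1(K,J) \times \Br(K),
\end{equation}
whose second component is evaluation at~$o$. The first component, with a
suitable choice of sign, has the following standard description. An Azumaya
algebra on~$C_K$ becomes isomorphic to $\sEnd(E)$ over~$\Kbar$ for some vector
bundle~$E$. Its descent datum is induced by isomorphisms
${}^\sigma\!E \otimes N_\sigma \to E$, where the $N_\sigma$ are line bundles, and
the algebra is sent to the class of $\sigma \mapsto N_\sigma$ in
$\HH^1(K,\Pic C_\Kbar) = \HH^1(K,J)$. We let $\alpha_\xi \in \Br(C)[n]$ be the
class corresponding to $([\xi],0)$.

We represent each $\xi_\sigma$ by a line bundle with a trivialization at~$o$.
There are then unique isomorphisms
${}^\sigma\xi_\tau \otimes \xi_\sigma \cong \xi_{\sigma\tau}$ that respect the
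trivializations, and we treat these as identifications.

\begin{definition}
A twisted bundle over~$K$ is a nonzero vector bundle~$E$ on~$C_\Kbar$ together
with isomorphisms $\varphi_\sigma \colon {}^\sigma\!E \otimes \xi_\sigma \to E$
for $\sigma \in G_K$, all coming from a finite Galois extension of~$K$, such that
$$
\varphi_\sigma \circ ({}^\sigma\!\varphi_\tau \otimes {\rm id})
 = a_{\sigma,\tau} \, \varphi_{\sigma\tau}
$$
for some scalars $a_{\sigma,\tau} \in \Kbar^*$. The $2$-cocycle~$a$ is called the
multiplier of~$E$.
\end{definition}

Rank, determinant and stability always refer to the underlying bundle
on~$C_\Kbar$. If $E$ is a twisted bundle, then $\sEnd(E)$ descends to an Azumaya
algebra on~$C_K$. By~\eqref{brauersplit} its class is $\alpha_\xi+\gamma$, where
$\gamma \in \Br(K)$ is the class of the fiber at~$o$. We call $\gamma$ the
{\em constant} of~$E$. Thus
\begin{equation}\label{indexrank}
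\ind(\alpha_\xi+\gamma) \mid \rank E .
\end{equation}
Up to a universal sign, $\gamma$ is the class of the multiplier. Rescaling the
$\varphi_\sigma$ changes the multiplier by an arbitrary coboundary. Hence if $E$
and $E'$ have the same constant, we may assume that they have the same
multiplier. Then $E \oplus E'$ is a twisted bundle with that constant, and
$\sHom(E,E')$ descends to a vector bundle on~$C_K$.

Let $Y$ be the torsor under~$J$ with $Y_\kbar = J_\kbar$ on which the Galois
action is given by $\sigma * y = \sigma(y)+\xi_\sigma$.

\begin{definition}
A cycle on~$Y$ over~$K$ is a finite formal sum $z = \sum_i m_i\,(L_i,y_i)$, with
$m_i \in \Z$, with $L_i \subset \Kbar$ a finite extension of~$K$, and with
$y_i \in Y(L_i)$. Its degree and its sum are
$$
\deg z = \sum_i m_i [L_i:K] \qquad \mbox{and} \qquad
s(z) = \sum_i m_i \sum_{\sigma \in G_K/G_{L_i}} \sigma * y_i \ \in J(\Kbar).
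$$
The cycle is effective if all $m_i$ are nonnegative. It is admissible if all the
degrees $[L_i:K]$ are divisible by~$n$.
\end{definition}

The field $L_i$ may be larger than the residue field of~$y_i$. A zero-cycle
on~$Y_K$ defines a cycle in this sense, whose degree and sum depend only on its
rational equivalence class over~$\Kbar$. For $\sigma \in G_K$ we have
$\sigma(s(z)) = s(z) - (\deg z)\xi_\sigma$, so $s(z) \in J(K)$ whenever $n$
divides $\deg z$.

\begin{lemma}\label{induced}
Let $z$ be a nonzero effective cycle on~$Y$ over~$K$, and suppose that
$\gamma \in \Br(K)$ is split by every field that occurs in~$z$. Then there is a
twisted bundle over~$K$ with rank $\deg z$, determinant $s(z)$, and
constant~$\gamma$.
\end{lemma}
\begin{proof}
By taking direct sums we reduce to the case $z = (L,y)$. Choose a
$2$-cocycle~$a$ that, as a multiplier, corresponds to the constant~$\gamma$. The
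functors $T_\sigma E = {}^\sigma\!E \otimes \xi_\sigma$, with the identifications
$T_\sigma T_\tau \cong T_{\sigma\tau}$ scaled by $a_{\sigma,\tau}$, define an
action of~$G_K$ on the category of vector bundles on~$C_\Kbar$. The twisted
bundles with multiplier~$a$ are the equivariant objects for this action.

Let $N$ be the line bundle of degree zero given by~$y$, trivialized at~$o$. For
$\sigma \in G_L$ there is a unique isomorphism $T_\sigma N \to N$ respecting the
trivializations. This makes $N$ a twisted bundle over~$L$ with multiplier~$1$.
The restriction of~$a$ to~$G_L$ is a coboundary, so after rescaling we may assume
that it is the multiplier of~$N$. The induced object
$\bigoplus_{\sigma \in G_K/G_L} T_\sigma N$ is then a twisted bundle over~$K$
with multiplier~$a$. Its summands are the line bundles $\sigma * y$, so its rank
and determinant are as claimed.
\end{proof}

The second construction is a twisted form of the bundles of
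Raynaud~\cite{raynaud}. Recall that a Galois-invariant class in $\Pic Y_\Kbar$
has an {\em obstruction} in $\Br(K)$, which is additive in the class and vanishes
if and only if the class comes from a line bundle on~$Y_K$. The use of theta
groups to bound this obstruction follows Clark~\cite{clark}.

\begin{proposition}\label{raynaudbundle}
The class of $\sL = \sO(n\Theta)$ in $\Pic Y_\kbar$ is Galois invariant, and its
obstruction is killed by~$n$. There is a twisted bundle of rank~$n^g$ over~$k$
whose constant is killed by~$n$.
\end{proposition}
\begin{proof}
Let $\sG$ be the theta group of~$\sL$, that is, the group of lifts to~$\sL$ of
the translations $t_\lambda$ with $\lambda \in J[n]$. It is a central extension
of $J[n]$ by~$\Gm$ (see~\cite[Section~23]{mumford}). Commutators in~$\sG$ lie
in~$\mu_n$ and $n$ is odd, so the $n$-th power map is a homomorphism
$\sG \to \Gm$. Its kernel is a Galois-stable extension of $J[n]$ by~$\mu_n$. Lift
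each $\xi_\sigma$ to an element $h_\sigma$ of this kernel, in a locally constant
way. The $h_\sigma$ identify $\sL$ with its conjugates on~$Y_\kbar$. The
obstruction is represented, up to sign, by the cocycle
$h_\sigma \, \sigma(h_\tau) \, h_{\sigma\tau}^{-1}$, which takes values
in~$\mu_n$. This proves the first statement.

Let $\sN$ be the Poincar\'e bundle on $C \times J$, trivialized along
$\{o\} \times J$, and set
$$
V = \pr_{C*}(\sN \otimes \pr_J^*\sL).
$$
On each fiber of $\pr_C$ the bundle $\sN \otimes \pr_J^*\sL$ is algebraically
equivalent to~$\sL$, so $V$ is a vector bundle of rank~$n^g$ on~$C$. For
$\lambda \in J[n](\kbar)$ there is a unique isomorphism
$(1 \times t_\lambda)^*\sN \cong \sN \otimes \pr_C^*\lambda$ respecting the
trivializations. An element of~$\sG$ above~$\lambda$ therefore gives an
isomorphism
$$
V_\kbar \otimes \lambda \cong
\pr_{C*}(1 \times t_\lambda)^*(\sN \otimes \pr_J^*\sL)_\kbar = V_\kbar .
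$$
These isomorphisms are compatible with the group law of~$\sG$ and with the Galois
action, and $\mu_n \subset \sG$ acts through $n$-th roots of unity. The
isomorphisms given by the $h_\sigma$ thus make $V_\kbar$ into a twisted bundle
whose multiplier takes values in~$\mu_n$.
\end{proof}

Let $r$ be a positive multiple of~$n$. The moduli space of semistable bundles of
rank~$r$ and trivial determinant on~$C$ is a geometrically integral projective
variety over~$k$. Its stable locus is smooth, and since $r \geq 3$ and $g \geq 2$
the complement of this locus has codimension at least~$2$ (see~\cite{dn}). The
group $J[n]$ acts on the moduli space by tensor product. We let $M$ be the twist
of the moduli space by~$\xi$, and $U \subset M$ the twist of the stable locus.

The algebras $\sEnd(E)$ form an Azumaya algebra of degree~$r$ on the product
of~$C$ and the stable locus. It is equivariant under $J[n]$, because
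$\sEnd(E \otimes \lambda) = \sEnd(E)$, so it gives an Azumaya algebra on
$C \times U$. We let
$$
c \in \Br(U)[r]
$$
be the class of its restriction to $\{o\} \times U$. Stable bundles have only
scalar endomorphisms. Hence the points $x \in U(K)$ are exactly the isomorphism
classes of stable bundles of rank~$r$ and trivial determinant on~$C_\Kbar$ that
can be made into twisted bundles over~$K$. The constant of such a twisted bundle
is~$c(x)$.

\section{Cycles on the twisted Jacobian over a local field}\label{sectionlocal}

In this section $K$ is a local field containing~$k$, and $n$ is a power of a
prime $p>g$. The residue characteristic of~$K$ may be equal to~$p$. Our aim is to
find an effective admissible cycle with sum zero whose degree is $n^g$ times an
integer prime to~$p$. The use of Tate duality to obtain zero-cycles of such a
degree goes back to Lichtenbaum~\cite{lichtenbaum} in dimension~$1$ and to
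Clark~\cite{clark} in general. The additional point here is the control of the
sum, and for this we need $g \geq 2$.

For $a \in J(\Kbar)$, let $\phi(a)$ be the class of $t_a^*\Theta-\Theta$. For all
$a,a' \in J(\Kbar)$ and every product~$Z$ of $g-2$ divisor classes on~$J_\Kbar$
we have
\begin{equation}\label{sums}
s\big(\Theta^{g-1} \cdot \phi(a)\big) = -(g-1)!\,a \qquad \mbox{and} \qquad
s\big(Z \cdot \phi(a) \cdot \phi(a')\big) = 0 .
\end{equation}
For the first formula, see~\cite[Section~5.4]{bl}. The left-hand side of the
second is a morphism $J \times J \to J$ that vanishes on both axes, so it is zero
by rigidity.

Let $L$ be a finite extension of~$K$. For $a \in J(L)$ the class $\phi(a)$
on~$Y_\Kbar$ is $G_L$-invariant, and we denote its obstruction by
$\langle a \rangle_L \in \Br(L)$. Up to sign, this is the Tate pairing of~$a$
with the torsor~$Y_L$. The homomorphism $\langle \cdot \rangle_L$ is therefore
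killed by~$n$ and satisfies
$\langle N_{L/K}\,a \rangle_K = \Cor_{L/K} \langle a \rangle_L$. By Tate
duality~\cite[Corollary~I.3.4]{milne}, it is zero if and only if
$Y(L) \neq \emptyset$.

\begin{lemma}\label{localprime}
Suppose that $n=p$. Then there is an admissible cycle~$z$ on~$Y$ over~$K$ with
$s(z)=0$ and $\deg z = p^g u$ for some integer~$u$ prime to~$p$.
\end{lemma}
\begin{proof}
Let $R \subset J(K)$ be the subgroup of all $a$ such that $ua$ is the sum of an
admissible cycle of degree zero for some integer~$u$ prime to~$p$. We claim the
following.
\begin{itemize}
\item[(i)] We have $p^{g-1}J(K) \subset R$.
\item[(ii)] There is an admissible cycle~$z_0$ with $s(z_0) \in p^{g-1}J(K)$
whose degree is $p^g$ times an integer prime to~$p$.
\end{itemize}
Given these, we have $u\,s(z_0) = s(z_1)$ for some $u$ prime to~$p$ and some
admissible cycle~$z_1$ of degree zero, and we can take $z = uz_0-z_1$.

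Suppose first that there is a point $y \in Y(K)$. Choose an extension $L/K$ of
degree~$p$. For $a \in J(K)$, the cycle $(L,y+a)-(L,y)$ has sum~$pa$, which
gives~(i) because $g \geq 2$. As $py \in J(K)$, the cycle $z_0 = p^{g-1}(L,y)$
satisfies~(ii).

Now suppose that $Y(K)$ is empty. Then $Y_K$ has order~$p$ in $\HH^1(K,J)$, so
every cycle is admissible. The map $\langle \cdot \rangle_K$ has image
$\Br(K)[p]$, so its kernel~$A$ has index~$p$ in~$J(K)$. By
Proposition~\ref{raynaudbundle} there is an $a \in J(K)$ such that the class
$D = p\Theta+\phi(a)$ has trivial obstruction. It is then the class of a divisor
on~$Y_K$. The zero-cycle $z_0 = D^g$ has degree $g!\,p^g$, and by~\eqref{sums} we
have
$$
s(z_0) = p^g s(\Theta^g) - g!\,p^{g-1}a .
$$
Since $s(\Theta^g) \in J(K)$ and $p>g$, this proves~(ii).

For $a' \in A$, the class $\phi(a')$ also comes from~$Y_K$. The zero-cycle
$D^{g-1} \cdot \phi(a')$ has degree zero and sum $-(g-1)!\,p^{g-1}a'$, so
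$p^{g-1}A \subset R$. As $g \geq 2$, to prove~(i) it suffices to find an element
$a_1 \in J(K) \setminus A$ with $pa_1 \in R$.

Choose a finite Galois extension $K'/K$ with $Y(K') \neq \emptyset$, and let
$K''$ be the fixed field of a $p$-Sylow subgroup of its Galois group. Then
$Y(K'')$ is empty and $K'/K''$ is a tower of extensions of degree~$p$. Some step
$L'/L$ of this tower has $Y(L) = \emptyset$ and a point $y \in Y(L')$. Choose
$a_2 \in J(L)$ with $\langle a_2 \rangle_L \neq 0$ and set $a_1 = N_{L/K}\,a_2$.
Corestriction is injective, so $a_1 \notin A$. The cycle $(L',y+a_2)-(L',y)$ has
sum $N_{L'/K}\,a_2 = pa_1$, as required.
\end{proof}

\begin{proposition}\label{localcycles}
There is an effective admissible cycle~$z$ on~$Y$ over~$K$ with $s(z)=0$ and
$\deg z = n^g u$ for some positive integer~$u$ prime to~$p$.
\end{proposition}
\begin{proof}
We first ignore effectivity and the sign of~$u$, and we use induction on~$n$, for
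all local fields and all cocycles at once. The case $n=p$ is
Lemma~\ref{localprime}, so write $n = pm$ with $m>1$. Let $Y'$ be the torsor
defined by the cocycle~$m\xi$, which takes values in~$J[p]$. By
Lemma~\ref{localprime} there is a cycle $z' = \sum_i m_i\,(L_i,y_i')$ on~$Y'$
with sum zero and degree $p^gu'$, where $p \nmid u'$ and $p \mid [L_i:K]$ for
all~$i$.

Choose $y_i \in J(\Kbar)$ with $my_i = y_i'$. On $G_{L_i}$, the cocycle
$\sigma \mapsto \xi_\sigma+\sigma(y_i)-y_i$ takes values in~$J[m]$, and
translation by~$y_i$ identifies the associated torsor with~$Y_{L_i}$. By the
induction hypothesis, there is thus a cycle~$z_i$ on~$Y$ over~$L_i$ with degree
$m^gu''$ and sum $m^gu''y_i$, where $p \nmid u''$, such that all its fields have
degree divisible by~$m$ over~$L_i$. After taking multiples, we may assume that
$u''$ does not depend on~$i$. Considered as a cycle over~$K$, the cycle~$z_i$ is
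admissible, and its sum is
$$
\sum_{\sigma \in G_K/G_{L_i}} m^gu''\big(\sigma(y_i)+\xi_\sigma\big)
 = m^{g-1}u'' \sum_{\sigma \in G_K/G_{L_i}} \big(\sigma(y_i')+m\xi_\sigma\big).
$$
Hence $z = \sum_i m_iz_i$ has sum $m^{g-1}u''s(z') = 0$ and degree $n^gu'u''$.

It remains to make $z$ effective. Let $(L,y)$ be a pair that occurs in~$z$, and
take $j>g$. Then $n^jy \in J(L)$, and
$$
(n^j-1)\,(L,y) + (L,\,y-n^jy)
$$
is an effective admissible cycle with sum zero and degree divisible
by~$n^{g+1}$. Adding one such cycle to~$z$ for each pair, with $j$ large,
finishes the proof.
\end{proof}

\section{Approximating twisted bundles}\label{sectionapprox}

We return to the notation of Section~\ref{sectionsetup}, with $r$ a positive
multiple of~$n$. Let $K$ be an extension of~$k$ and let $V$ be a twisted bundle
of rank~$r$ over~$K$ with constant~$\gamma$. We make no assumption on its
determinant. We parametrize twisted bundles with trivial determinant as
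elementary modifications of the bundles $V_m = V \otimes \sO(mo)$, for large~$m$.

The bundle of hyperplanes in~$V$ descends to a Severi-Brauer scheme
$\sP \to C_K$ with class $\pm(\alpha_\xi+\gamma)$. As $n$ divides~$r$, the class
of $\det V_m$ is Galois invariant. As $C$ has a rational point, the linear system
$|\det V_m|$ is a projective space over~$K$. Let $Q_m$ be the variety of pairs
$(\Delta,h)$, where $\Delta \in |\det V_m|$ is reduced and $h$ is a section
of~$\sP$ over~$\Delta$. It is smooth over a dense open subset of $|\det V_m|$,
and its fiber above~$\Delta$ is the Weil restriction of~$\sP|_\Delta$. In
particular $Q_m$ is smooth and geometrically integral.

Let $K'$ be an extension of~$K$. For $q = (\Delta,h) \in Q_m(K')$, let
$E_q \subset V_m$ be the sheaf of sections whose value at each geometric point
of~$\Delta$ lies in the hyperplane given by~$h$. The isomorphisms
$\varphi_\sigma$ preserve this subsheaf. Thus $E_q$ is a twisted bundle of
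rank~$r$ over~$K'$ with trivial determinant and constant~$\gamma$.

\begin{lemma}\label{hecke}
Let $E$ be a twisted bundle of rank~$r$ over~$K'$ with trivial determinant and
constant~$\gamma$. For all sufficiently large~$m$ there is a point
$q \in Q_m(K')$ with $E_q \cong E$.
\end{lemma}
\begin{proof}
The bundle $\sHom(E,V_m)$ descends to~$C_{K'}$, and for large~$m$ it is generated
by its global sections. By Bertini's theorem, a general section is transversal to
the stratification by rank. Its determinant then has a reduced divisor of zeros
$\Delta \in |\det V_m|$, along which the section has corank~$1$. Since $K'$ is
infinite, there is such a section defined over~$K'$. Its image is~$E_q$ for a
point $q \in Q_m(K')$.
\end{proof}

Applying the lemma with $K' = \Kbar$ to a stable bundle, we see that for
large~$m$ the open subset $Q_m^{\rm s} \subset Q_m$ on which $E_q$ is stable is
nonempty. The classifying map $q \mapsto E_q$ is Galois equivariant, so it is a
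morphism
$$
f \colon Q_m^{\rm s} \to U_K
$$
over~$K$. We have $c(f(q)) = \gamma$ for every point~$q$.

\begin{corollary}\label{localpoints}
Suppose that $K$ is a local field and that there is an effective admissible cycle
on~$Y$ over~$K$ with degree~$r$ and sum zero. Then for every
$\gamma \in \Br(K)[n]$, the set of all $x \in U(K)$ with $c(x) = \gamma$ is open
and nonempty.
\end{corollary}
\begin{proof}
The fields of an admissible cycle split~$\gamma$. By Lemma~\ref{induced} there is
a twisted bundle~$V$ of rank~$r$ over~$K$ with trivial determinant and
constant~$\gamma$. By Lemma~\ref{hecke} with $E=V$, the smooth and geometrically
integral variety~$Q_m$ has a $K$-point for large~$m$. Its $K$-points are then
Zariski dense, so one of them lies in~$Q_m^{\rm s}$ and we can apply~$f$. The set
is open because evaluation is locally constant.
\end{proof}

\begin{proposition}\label{approximation}
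Suppose that $K$ is a number field and that $\gamma \in \Br(K)[n]$ is the
constant of a twisted bundle of rank~$r$ over~$K$. Let $S$ be a nonempty finite
set of finite places of~$K$ such that all places outside~$S$ are good for
$\alpha_\xi+\gamma$. For each $v \in S$, let $x_v \in U(K_v)$ be a point with
$c(x_v) = \gamma_v$. Then there is a point $x \in U(K)$ with $c(x) = \gamma$ that
is arbitrarily close to~$x_v$ for all $v \in S$.
\end{proposition}
\begin{proof}
Let $V$ be the given twisted bundle. By Lemma~\ref{hecke}, for large~$m$ there
are points $q_v = (\Delta_v,h_v) \in Q_m^{\rm s}(K_v)$ with $f(q_v) = x_v$ for
all $v \in S$. Choose a divisor $\Delta \in |\det V_m|$ over~$K$ that is close to
all the~$\Delta_v$. It is reduced, and by the implicit function theorem the fiber
of~$Q_m$ above~$\Delta$ has a $K_v$-point $q_v'$ close to~$q_v$ for each
$v \in S$.

Let $P$ be a closed point of~$\Delta$. The Severi-Brauer variety~$\sP_P$ over
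$K(P)$ has local points at the places above~$S$, given by the~$q_v'$. It has
local points at all other places as well, because these lie above good places.
By~\eqref{abhn} it is a projective space. The fiber of~$Q_m$ above~$\Delta$ is
therefore a product of Weil restrictions of projective spaces, so it has a
$K$-point~$q$ close to all the~$q_v'$. Then $q$ lies in~$Q_m^{\rm s}$, and we
take $x = f(q)$.
\end{proof}

To apply this proposition we need a global twisted bundle with the given
constant. The next result provides such bundles over an extension whose degree we
do not control. It relies on the following case of a theorem of
Moret-Bailly~\cite[Th\'eor\`eme~1.3]{moretbailly}. Let $Z$ be a smooth and
geometrically integral variety over a number field~$k$, let $S$ be a finite set
of finite places, and let $\Omega_v \subset Z(k_v)$ be a nonempty open subset for
each $v \in S$. Then there are a finite extension $k'/k$ in which all $v \in S$
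split completely, and a point of $Z(k')$ that lies in~$\Omega_v$ at every place
above every $v \in S$.

\begin{proposition}\label{splitfield}
Suppose that $k$ is a number field, and let $S$ be a finite set of finite places
of~$k$. Suppose that for each $v \in S$ there is an effective admissible
cycle~$z_v$ of degree~$r$ on~$Y$ over~$k_v$. Then there is a finite extension
$k'/k$, in which all $v \in S$ split completely, with the following property.
Every class $\gamma' \in \Br(k')[n]$ that is trivial at all places not above~$S$
is the constant of a twisted bundle of rank~$r$ over~$k'$.
\end{proposition}
\begin{proof}
Let $Z$ be the variety of \'etale subschemes of length~$r$ of $Y \times \A^1$. It
is smooth and geometrically integral. Let $L_v$ be the product of the fields that
occur in~$z_v$, taken with their multiplicities. The cycle~$z_v$ gives a point of
$Y(L_v)$. Together with a generator of the \'etale algebra~$L_v$ over~$k_v$, it
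defines a point of~$Z(k_v)$. By Krasner's lemma, this point has a
neighborhood~$\Omega_v$ consisting of subschemes whose algebra is isomorphic
to~$L_v$.

Moret-Bailly's theorem yields a field~$k'$, an \'etale algebra~$L$ of degree~$r$
over~$k'$, and a point of~$Y(L)$, such that $L \otimes_{k'} k'_w \cong L_v$ for
every place~$w$ above every $v \in S$. This is an effective cycle of degree~$r$
on~$Y$ over~$k'$. All local degrees of $L/k'$ above~$S$ are divisible by~$n$.
By~\eqref{abhn}, each factor of~$L$ thus splits every class~$\gamma'$ as in the
statement, and Lemma~\ref{induced} applies.
\end{proof}

\section{Divisors that split a Brauer class}\label{sectionsplit}

In this section $X$ is an arbitrary curve and $b$ is an element of $\Br(X)$. We
say that a divisor on~$X$ {\em splits}~$b$ if $b$ vanishes at every closed point
of its support. We prove a local-global principle for such divisors by
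approximating local divisors within a linear system. This technique is due to
Salberger~\cite{salberger}; see Frossard~\cite{frossard} for its use on
Severi-Brauer fibrations over curves. Our situation is simpler, because $b$ is
unramified.

\begin{lemma}\label{limits}
Suppose that $X$ is defined over a local field~$K$. Let $(s_j)$ be a sequence of
nonzero sections of a line bundle on~$X$ that converges to a nonzero section~$s$,
and let $x_j$ be a closed point at which $s_j$ vanishes. After passing to a
subsequence, the $x_j$ have the same residue field~$L$, they are represented by
points of~$X(L)$ that converge to a zero $x \in X(L)$ of~$s$, and we have
$b(x_j) = b(x)$ in $\Br(L)$. In particular, the nonzero sections whose divisor
splits~$b$ form an open set.
\end{lemma}
\begin{proof}
The degrees of the $x_j$ are bounded, and $K$ has only finitely many extensions
of bounded degree. For each of these extensions~$L$, the space $X(L)$ is compact
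and the evaluation of~$b$ on it is locally constant.
\end{proof}

\begin{proposition}\label{moving}
Suppose that $X$ is defined over a number field~$k$ and that $b$ is killed by an
odd integer $N>1$. Let $z$ be a divisor on~$X$. Suppose that for every finite
place~$v$, the class of~$z$ in $\Pic(X_{k_v})/N\Pic(X_{k_v})$ is represented by a
divisor that splits~$b$. Then the class of~$z$ in $\Pic(X)/N\Pic(X)$ is
represented by an effective divisor that splits~$b$.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the set of places that are not good for~$b$. It is a finite set
of finite places. For $v \in \Sigma$, write $z \sim A_v+NB_v$ on~$X_{k_v}$, where
$A_v$ splits~$b$. After changing the coefficients of~$A_v$ by multiples of~$N$,
we may assume that $A_v$ is effective. Choose a divisor~$H$ of large degree
on~$X$. Then for each $v \in \Sigma$, the divisor $B_v+H$ is linearly equivalent
to a reduced effective divisor~$D_v$ that is disjoint from~$A_v$. Set
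$\sL = \sO(z+NH)$. As $A_v+(N-1)D_v$ has large degree, the restriction map
\begin{equation}\label{restriction}
\HH^0(X_{k_v},\sL) \to \HH^0(D_v,\sL|_{D_v})
\end{equation}
is surjective.

Fix $v \in \Sigma$, and let $s$ be a section of~$\sL$ over~$k_v$ with divisor
$A_v+ND_v$. For each closed point~$y$ of~$D_v$, choose a local parameter~$\tau_y$
at~$y$. By the surjectivity of~\eqref{restriction} there is a section~$t$ such
that, for every~$y$, the value at~$y$ of the function $h_y = t\tau_y^N/s$ is a
uniformizer of the local field~$k_v(y)$. We claim that the divisor of
$s+\varepsilon^Nt$ splits~$b$ for all sufficiently small
$\varepsilon \in k_v^*$.

If not, then by Lemma~\ref{limits} there are a finite extension $L/k_v$, a
sequence $\varepsilon_j \to 0$ in~$k_v^*$, and zeros $x_j \in X(L)$ of
$s+\varepsilon_j^Nt$ that converge to a zero $x \in X(L)$ of~$s$ with
$b(x) \neq 0$. Since $A_v$ splits~$b$, the point~$x$ lies above a point~$y$
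of~$D_v$, and it embeds $k_v(y)$ into~$L$. For large~$j$ we have
$$
\tau_y(x_j)^N = -\varepsilon_j^N h_y(x_j),
$$
and the normalized valuation of $h_y(x_j)$ in~$L$ equals that of $h_y(x)$, which
is the ramification index of $L/k_v(y)$. This index is therefore divisible
by~$N$. It follows that $L$ splits $b(y)$, which contradicts $b(x) \neq 0$ and
proves the claim.

By Lemma~\ref{limits} and weak approximation in $\HH^0(X,\sL)$, there is a
nonzero section over~$k$ whose divisor~$D$ splits~$b$ over~$k_v$ for all
$v \in \Sigma$. The other places are good, so for each closed point~$x$ of~$D$
the class $b(x)$ is everywhere locally trivial. By~\eqref{abhn} it is zero.
\end{proof}

\section{The index of a Brauer class}\label{sectionindex}

We now show that the constant of a twisted bundle can be changed without
increasing the index, provided that suitable local cycles exist. We use the
notation of Section~\ref{sectionsetup}, with $k$ a number field, $n$ a power of
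an odd prime~$p$, and $r$ a positive multiple of~$n$.

\begin{proposition}\label{changeconstant}
Take $\beta,\gamma \in \Br(k)[n]$. Let $S$ be a nonempty finite set of finite
places of~$k$ such that every place $v \notin S$ is good for~$\alpha_\xi$ and
satisfies $\beta_v = \gamma_v = 0$. Assume the following.
\begin{itemize}
\item[(a)] There is a twisted bundle of rank~$r$ over~$k$ with constant~$\gamma$.
\item[(b)] For each $v \in S$ there is an effective admissible cycle on~$Y$
over~$k_v$ with degree~$r$ and sum zero.
\end{itemize}
Then the index of $\alpha_\xi+\beta$ divides~$r$.
\end{proposition}
\begin{proof}
Let $N$ be the largest power of~$p$ that divides~$r$, and let $b \in \Br(U)[N]$
be the $p$-primary component of $c-\beta$. We will find a closed point of~$U$ of
degree prime to~$p$ at which $b$ vanishes.

\smallskip
{\em Step 1: a rational point and an auxiliary field.}
By Corollary~\ref{localpoints} and Proposition~\ref{approximation} there is a
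point $x_0 \in U(k)$ with $c(x_0) = \gamma$. By Corollary~\ref{localpoints} we
can also choose, for each $v \in S$, a point $x_v \in U(k_v)$ different
from~$x_0$ with $c(x_v) = \beta_v$.

Let $k'$ be the field given by Proposition~\ref{splitfield} and set $d = [k':k]$.
For each $v \in S$, choose one of the $d$ places of~$k'$ above~$v$ and call
it~$w_v$. We prescribe local Brauer classes by
$$
\gamma'_w = \left\{
\begin{array}{ll}
\beta_v & \mbox{if } w = w_v \mbox{ for some } v \in S, \\
\gamma_v & \mbox{if } w \mbox{ lies above } v \in S \mbox{ and } w \neq w_v, \\
0 & \mbox{if } w \mbox{ does not lie above } S.
\end{array}
\right.
$$
The sum of their invariants is
$\sum_{v \in S} \inv_v \beta_v + (d-1)\sum_{v \in S} \inv_v \gamma_v = 0$.
By~\eqref{abhn} they come from a class $\gamma' \in \Br(k')[n]$. By the choice
of~$k'$, this class is the constant of a twisted bundle of rank~$r$ over~$k'$.
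All places of~$k'$ not above~$S$ are good for $\alpha_\xi+\gamma'$, so
Proposition~\ref{approximation} applies to $k'$ and~$\gamma'$.

\smallskip
{\em Step 2: local curves.}
Embed $M$ in a projective space over~$k$ and fix an integer $e \geq \max(2,d)$.
Let $T$ be the affine space of $(\dim M-1)$-tuples of forms of degree~$e$ that
vanish at~$x_0$. Let $T^0 \subset T$ be the open set of all~$F$ for which the
subscheme $X_F \subset M$ defined by~$F$ is smooth of dimension~$1$ and contained
in~$U$. Such an~$X_F$ is geometrically connected, because it is cut out by fewer
than $\dim M$ hypersurfaces in a geometrically integral projective variety. The
$X_F$ thus form a smooth projective family of curves over~$T^0$, with
section~$x_0$.

Fix $v \in S$. The forms of degree~$e$ that vanish at $x_0$ and~$x_v$ generate
the ideal sheaf of these two smooth points of~$M$, and $M \setminus U$ has
codimension at least~$2$. By Bertini's theorem there is an $F_v \in T^0(k_v)$
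with $x_v \in X_{F_v}$.

The rule $(F,y) \mapsto [y-x_0]$ defines a morphism from the family of curves to
its relative Jacobian, which is an abelian scheme over~$T^0$. Multiplication
by~$N$ on this abelian scheme is \'etale. Its image on $k_v$-points is therefore
open, and it contains the zero section. Hence there are open neighborhoods
$\Omega_v \subset T^0(k_v)$ of~$F_v$ and $W_v \subset U(k_v)$ of~$x_0$ such that
\begin{equation}\label{divisible}
[y-x_0] \in N\Pic(X_F) \qquad \mbox{for all } F \in \Omega_v \mbox{ and all }
y \in W_v \cap X_F(k_v).
\end{equation}
We shrink $W_v$ so that $c$ takes the constant value~$\gamma_v$ on it.

\smallskip
{\em Step 3: a closed point and a global curve.}
For each $v \in S$, set $y_{w_v} = x_v$. For the other places~$w$ above~$v$,
choose points $y_w \in W_v \cap X_{F_v}(k_v)$ that are distinct from each other
and from $x_0$ and~$x_v$. Then $c(y_w) = \gamma'_w$ for all $w$ above~$S$. By
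Proposition~\ref{approximation} there is a point $x' \in U(k')$ with
$c(x') = \gamma'$ whose localizations $x'_w \in U(k_v)$ are as close as we wish
to the~$y_w$. We may assume that $x'_w \in W_v$ for $w \neq w_v$. We may also
assume that for each~$v$ the $d$ points~$x'_w$ are distinct and different
from~$x_0$. In particular $x'$ defines a closed point of~$U$ with residue
field~$k'$.

Let $T' \subset T$ be the linear subspace of tuples that vanish at this closed
point. It is defined over~$k$, and $T'(k_v)$ consists of the tuples in $T(k_v)$
that vanish at the $d$ points~$x'_w$. Any $d+1$ distinct points impose
independent conditions on forms of degree $e \geq d$. The subspace $T'(k_v)$
therefore varies continuously with the points~$x'_w$. As these tend to the~$y_w$,
it tends to a subspace that contains~$F_v$. If $x'$ is chosen close enough to
the~$y_w$, then $T'(k_v)$ meets~$\Omega_v$ for every $v \in S$. By weak
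approximation there is an $F \in T'(k)$ that lies in all the~$\Omega_v$. The
curve $X = X_F$ is defined over~$k$, it is contained in~$U$, and it contains
$x_0$ and~$x'$.

\smallskip
{\em Step 4: moving the divisor.}
Consider the divisor
$$
z = x' - (d-1)\,x_0
$$
of degree~$1$ on~$X$. We have $b(x') = \gamma'-\beta$ and
$b(x_0) = \gamma-\beta$. For $v \notin S$, both classes are trivial at all places
above~$v$, so $z$ itself splits~$b$ over~$k_v$. For $v \in S$, we have on
$X_{k_v}$ the equality
$$
z = x'_{w_v} + \sum_{w \mid v, \ w \neq w_v} (x'_w-x_0).
$$
By~\eqref{divisible}, the class of~$z$ modulo $N\Pic(X_{k_v})$ is that of the
point~$x'_{w_v}$. This point splits~$b$, since $\gamma'_{w_v} = \beta_v$.

Proposition~\ref{moving} now gives an effective divisor on~$X$ that splits~$b$
and whose degree is congruent to~$1$ modulo~$N$. One of its closed points~$x$ has
degree prime to~$p$. By~\eqref{indexrank}, the class $\alpha_\xi+c(x)$
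on~$C_{k(x)}$ has index dividing~$r$. Since $b(x) = 0$, its $p$-primary component
is $\alpha_\xi+\beta$. Thus the index of $\alpha_\xi+\beta$ over~$k(x)$
divides~$r$. As $[k(x):k]$ is prime to~$p$, the same holds over~$k$.
\end{proof}

The main result follows. In its statement, $C$ need not have a rational point.

\begin{theorem}\label{maintheorem}
Let $C$ be a curve of genus $g \geq 2$ over a number field~$k$, and let
$\alpha \in \Br(C)$ be a class whose period is prime to~$g!$. Then
$\ind(\alpha)$ divides $\per(\alpha)^g$.
\end{theorem}
\begin{proof}
By primary decomposition, we may assume that the period~$n$ of~$\alpha$ is a
nontrivial power of a prime $p>g$. Then $p$ is odd and does not divide $2g-2$, so
a canonical divisor on~$C$ contains a closed point of degree prime to~$p$. After
replacing $k$ by its residue field, we may assume that there is a point
$o \in C(k)$. The map $\HH^1(k,J[n]) \to \HH^1(k,J)[n]$ is surjective.
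By~\eqref{brauersplit} we can therefore write $\alpha = \alpha_\xi+\beta$ for a
cocycle~$\xi$ with values in~$J[n]$ and a class $\beta \in \Br(k)[n]$.

By Proposition~\ref{raynaudbundle} there is a twisted bundle~$V$ of rank~$n^g$
over~$k$ with constant $\gamma \in \Br(k)[n]$. Choose a set~$S$ for
$\beta$ and~$\gamma$ as in Proposition~\ref{changeconstant}. By
Proposition~\ref{localcycles}, for each $v \in S$ there is an effective
admissible cycle on~$Y$ over~$k_v$ with sum zero and degree $n^gu_v$, where $u_v$
is prime to~$p$. Set $u = \prod_{v \in S} u_v$ and $r = n^gu$. Then
$V^{\oplus u}$ satisfies assumption~(a) of Proposition~\ref{changeconstant}, and
multiples of the local cycles satisfy assumption~(b). We conclude that
$\ind(\alpha)$ divides~$n^gu$. It is a power of~$p$, so it divides~$n^g$.
\end{proof}

\begin{corollary}\label{genustwo}
Let $C$ be a curve of genus~$2$ over a number field. Then every
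$\alpha \in \Br(C)$ of odd period satisfies $\ind(\alpha) \mid \per(\alpha)^2$.
\end{corollary}
\begin{proof}
This is the case $g=2$ of Theorem~\ref{maintheorem}.
\end{proof}

\begin{remark}\label{sharp}
The bound of Corollary~\ref{genustwo} is attained for every odd period~$n$, by an
unramified variant of the example of Jacob and Tignol in the appendix
to~\cite{saltman}. Let $C$ be a curve of genus~$2$ whose stable reduction at a
place $v \nmid n$ consists of two lines meeting in three points. Enlarge $k$ so
that $C$ has a rational point, $\mu_n$ and $J[n]$ are rational, and the stable
model is defined at~$v$ with its lines and nodes rational over the residue
field~$\F$. One of the lines defines a discrete valuation of~$k(C)$ that is
unramified over~$v$ and has residue field~$\F(x)$, where we put the nodes at
$x = 0,1,\infty$.

The specialization map from $J[n]$ to the first homology group of the dual graph
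with coefficients in $\Z/n\Z$ is surjective (see~\cite[Expos\'e~IX]{sga}). Hence
there are functions $f_1,f_2 \in k(C)^*$, with divisors divisible by~$n$, that
reduce to $x$ and $x-1$ modulo $n$-th powers. Let $\pi \in k$ be a uniformizer
at~$v$, and let $\eta \in k$ be a unit at~$v$ whose reduction generates~$\F^*$.
The sum of symbols $\alpha = (f_1,\pi)_n+(f_2,\eta)_n$ lies in $\Br(C)[n]$. By
the index formula for complete discretely valued fields, its index over the
completion of~$k(C)$ is $n$ times the index of $(x-1,\eta)_n$
over~$\F(x^{1/n})$. The latter class has a residue of order~$n$ at $x^{1/n}=1$.
Thus $n^2$ divides $\ind(\alpha)$, and by Corollary~\ref{genustwo} the
class~$\alpha$ has period~$n$ and index~$n^2$.
\end{remark}

\end{document}
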